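\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newtheorem{cor}[thm]{COROLLARY}
\theoremstyle{definition}
\newtheorem{defi}[thm]{DEFINITION}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\aA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathscr L}
\newcommand{\cP}{\mathscr P}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Entropy dissipation and quantum memory in two dimensions]
{Entropy dissipation and the absence of self-correcting quantum memory for commuting Hamiltonians in two dimensions}
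\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Davies semigroup of an arbitrary finite-range commuting Hamiltonian on a two-dimensional lattice, at an arbitrary positive temperature. Such a semigroup may relax exponentially slowly. We prove that its slow modes are always classical: its Dirichlet form dominates, with a constant independent of the volume, the Dirichlet form of an entanglement-breaking channel that satisfies the same detailed balance condition. It follows that the system dissipates relative entropy at a rate bounded from below for as long as it holds a qubit. A qubit encoded at thermal equilibrium is therefore lost in a time independent of the system size, and under any encoding and any decoding it is lost in a time at most linear in the number of sites. We assume neither translation invariance, nor a stabilizer or anyon structure, nor uniqueness of the phase.
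\end{abstract}

\maketitle

\centerline{Keywords: quantum Markov semigroup, detailed balance, entropy, quantum memory.}

\section{Introduction}

A finite quantum system that is weakly coupled to a heat bath evolves by a quantum Markov semigroup (QMS) $\cP_t=e^{t\cL}$ which satisfies detailed balance with respect to the Gibbs state $\sigma$ \cite{Al76,Da74}. Carlen and Maas \cite{CM17} expressed the generator of such a semigroup through derivations, identified the dual evolution as a gradient flow of the relative entropy $D(\cdot\|\sigma)$, and obtained sharp rates of entropy decay for free Bose and Fermi systems. For interacting lattice systems, rates that do not depend on the volume are now known at high temperature and in one dimension \cite{CDL26,GGW26}, and for Abelian quantum double models \cite{S26}.

All of these results say that the bath erases everything. No such statement holds in general, since the planar Ising ferromagnet keeps a bit for an exponentially long time at low temperature \cite{Th89}. One must then ask what kind of information can survive. In four dimensions a qubit can \cite{AHHH10,DKLP02}, and a system with this property is called a \emph{self-correcting quantum memory}. It has long been expected that no such system exists in two dimensions; see the review \cite{BLPSW16}.

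The rigorous evidence is of two kinds. The first concerns the structure of the Hamiltonian. Planar stabilizer codes have bounded energy barriers \cite{BT09}, and related obstructions hold for commuting projector codes \cite{HP12,LP13}. Hastings \cite{Ha11} showed that Gibbs states of planar commuting Hamiltonians have no topological order. These results do not bound the lifetime under the thermal dynamics. The second kind does, by bounding the spectral gap of $\cL$. This has been done for the toric code \cite{AFH09}, for stabilizer Hamiltonians in terms of a generalized energy barrier \cite{Te17}, and for Abelian \cite{KLT16} and non-Abelian \cite{LPP23} quantum doubles. The Ising model shows that a proof for general Hamiltonians cannot go through the gap.

We give such a proof for all commuting Hamiltonians. Let $\cE$ be the Dirichlet form of $\cL$. In Theorem~\ref{main} we construct an \emph{entanglement-breaking} channel $\Theta$, that is, a measurement followed by a preparation, such that
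\begin{equation}\label{intro1}
\langle X,(I-\Theta)X\rangle_\sigma\le 5t_*\,\cE(X)\qquad\text{for all }X\ .
\end{equation}
The time $t_*$ depends only on the temperature, the strength of the interaction and the rates of the bath. A spectral gap would be the same inequality with $\Theta X$ replaced by $\tr[\sigma X]\one$. Thus \eqref{intro1} is a Poincar\'e inequality modulo classical information, and it holds at critical points, at phase coexistence and in the presence of disorder. The same construction shows that slow observables almost commute (Theorem~\ref{comm}):
\begin{equation}\label{intro2}
\|[X,Z]\|_\sigma\le 2\sqrt{t_*}\,\Big(\|Z\|\,\cE(X)^{1/2}+\|X\|\,\cE(Z)^{1/2}\Big)\ .
\end{equation}
The criterion for thermal stability used in \cite{AFH09,AHHH10} asks for two anticommuting involutions whose Dirichlet forms vanish as the volume grows. By \eqref{intro2} it is never met.

From \eqref{intro1} we obtain an entropy dissipation inequality that is valid for all states of the system and of an arbitrary reference system (Theorem~\ref{diss}). It implies that at time $T$ the joint state is within trace distance
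\[
\sqrt{10\,t_*\,\big(D_0-D_T\big)/T}
\]
of a separable state, where $D_0-D_T$ is the relative entropy dissipated so far (Theorem~\ref{life}). This quantity is bounded for encodings at equilibrium, and it is $O(n)$ on $n$ sites for all encodings. These two time scales, $O(1)$ and $O(n)$, are the ones that a uniform spectral gap gives for the toric code. We know of no earlier bound of either kind for general commuting Hamiltonians.

The proof rests on one observation. If every sixth row is removed from the lattice, what remains is a union of strips, and each strip is one-dimensional. We show that a slow observable can therefore be moved onto the removed rows. It can equally be moved onto a second family of rows that is disjoint from the first, and observables in disjoint regions commute. Moving logical operators off a region and then appealing to no-cloning is the method of Bravyi, Poulin and Terhal \cite{BPT10,BT09} at zero temperature. The use of centers of commuting local algebras goes back to Bravyi and Vyalyi \cite{BV05}. To handle the strips we combine the perturbation argument of Holley and Stroock \cite{HS87} with a random deletion of interactions in the manner of Edwards and Sokal \cite{ES88}, a device that also underlies \cite{Ha11}. Bergamaschi, Chen and Vazirani \cite{BCV25} relate small entropy production to the recoverability of \emph{small} regions. Here the regions have to cover the lattice, and the estimate has to be linear and uniform in their size.

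Two questions remain open. We use the commutativity of the interactions throughout, and we prove nothing about noncommuting Hamiltonians. And for encodings far from equilibrium our bound excludes superlinear lifetimes, in particular exponential ones, but it does not exclude a slower growth with $n$.

\subsection{Preliminary definitions and notation}

Let $\Lambda=\{1,\dots,L_1\}\times\{1,\dots,L_2\}$ with $L_1,L_2\ge2$, let $n=|\Lambda|$, and let $\aA=\bigotimes_{x\in\Lambda}M_d(\C)$. For $F\subset\Lambda$, $\aA_F$ is the subalgebra of operators supported in $F$, and $\tau_F:\aA\to\aA_{F^c}$ is the normalized partial trace over $F$. A \emph{plaquette} is a $2\times2$ square of sites in $\Lambda$.

\begin{defi}[Commuting Hamiltonian]
A \emph{commuting Hamiltonian of strength $J$} is a sum over plaquettes
\begin{equation}\label{ham}
H=\sum_p h_p\ ,\qquad h_p=h_p^*\in\aA_p\ ,\quad \|h_p\|\le J\ ,\quad [h_p,h_q]=0\ .
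\end{equation}
\end{defi}

Commuting Hamiltonians of any finite range, on a rectangle or a torus, reduce to this form; see Remark~\ref{block}. We fix $H$ and $\beta>0$, and put $\sigma=e^{-\beta H}/\tr[e^{-\beta H}]$ and $\alpha_t(X)=e^{itH}Xe^{-itH}$. We also fix the constants
\begin{equation}\label{const}
K=2e^{2\beta J}\ ,\qquad m=\lceil 6\log_2K\rceil\ ,\qquad \kappa=42\,K^{20}(4mK^6)^m\ .
\end{equation}
Note that $\log\kappa=O((1+\beta J)^2)$, and that $\kappa$ depends neither on $\Lambda$ nor on $d$.

We write $\|\cdot\|$ for the operator norm, and $\|\cdot\|_1$, $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms. A dagger denotes the Hilbert--Schmidt adjoint. For $\varphi>0$, not necessarily normalized, the GNS inner product and norm are
\[
\langle Y,X\rangle_\varphi=\tr[\varphi Y^*X]\ ,\qquad \|X\|_\varphi=\|X\varphi^{1/2}\|_2\ ,
\]
and $\dist_\varphi$ is the corresponding distance. The quantity $\|X\|_\varphi^2$ is linear and increasing in $\varphi$. A unital completely positive map satisfies the \emph{detailed balance condition} ($\sigma$-DBC) if it is self-adjoint for $\langle\cdot,\cdot\rangle_\sigma$. Its adjoint then leaves $\sigma$ invariant.

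\begin{defi}[Entanglement-breaking map]
A map $\Theta$ on $\aA$ is \emph{entanglement-breaking} if $\Theta X=\sum_z\tr[\varphi_zX]M_z$, with density matrices $\varphi_z$ and operators $M_z\ge0$ such that $\sum_zM_z=\one$. We use the same term for $\Theta^\dagger$.
\end{defi}

These maps form a compact convex set that is stable under composition with channels on either side. Applied to one half of a bipartite state, they produce a separable state \cite{HSR03}.

We shall adjoin a finite-dimensional \emph{reference system} $R$ with algebra $\aA_R$. Maps on $\aA$ are then extended by the identity on $\aA_R$, and $\sigma$ stands for $\sigma\otimes\one$. An inequality between quadratic forms on $\aA$ extends to $\aA\otimes\aA_R$ by expansion in the matrix units of $\aA_R$.

\section{Davies generators and their Dirichlet forms}

For each site $x$, let $\{S_{x,a}\}_{a=1}^{d^2}$ be a self-adjoint basis of $\aA_{\{x\}}$ that is orthonormal for the normalized trace. Decompose it into Bohr frequencies,
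\[
S_{x,a}=\sum_\omega S_{x,a}(\omega)\ ,\qquad \alpha_t\big(S_{x,a}(\omega)\big)=e^{-it\omega}S_{x,a}(\omega)\ .
\]
Then $S_{x,a}(\omega)^*=S_{x,a}(-\omega)$ and $\sigma S_{x,a}(\omega)\sigma^{-1}=e^{\beta\omega}S_{x,a}(\omega)$. Only the plaquettes containing $x$ act on $S_{x,a}$, so $|\omega|\le 8J$.

\begin{defi}[Davies generator]
Let $\gamma>0$, and let the rates $\gamma_{x,a}$ satisfy $\gamma_{x,a}(-\omega)=e^{-\beta\omega}\gamma_{x,a}(\omega)$ and $\gamma_{x,a}(\omega)\ge\gamma$ for $|\omega|\le8J$. The \emph{Davies generator} is
\begin{equation}\label{davies}
\cL X=\sum_{x,a,\omega}\gamma_{x,a}(\omega)\Big(S_{x,a}(\omega)^*XS_{x,a}(\omega)-\tfrac12\big\{S_{x,a}(\omega)^*S_{x,a}(\omega),X\big\}\Big)\ .
\end{equation}
We set $t_*=2\kappa/\gamma$.
\end{defi}

This is the normal form of \cite[Theorem 3.1]{CM17}, with $V_j=(\frac12\gamma_{x,a}(\omega)e^{-\beta\omega/2})^{1/2}S_{x,a}(\omega)$ and $\omega_j=-\beta\omega$. Hence $e^{t\cL}$ satisfies the $\sigma$-DBC, and by \cite[Section 5]{CM17} its Dirichlet form is
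\begin{equation}\label{dirichlet}
\cE(X):=-\langle X,\cL X\rangle_\sigma=\frac12\sum_{x,a,\omega}\gamma_{x,a}(\omega)\,\big\|[S_{x,a}(\omega),X]\big\|_\sigma^2\ .
\end{equation}

We shall mostly work with a simpler form, which does not involve the frequencies. For $\varphi>0$ let
\begin{equation}\label{bare}
\cD_x^\varphi(X)=\int\|[U_x,X]\|_\varphi^2\dd U_x=\frac1{d^2}\sum_a\|[S_{x,a},X]\|_\varphi^2\ ,\qquad \cD(X)=\sum_{x\in\Lambda}\cD_x^\sigma(X)\ ,
\end{equation}
where $\dd U_x$ is the Haar probability measure on the unitary group of the site $x$. The form $\cD_x^\varphi$ is linear and increasing in $\varphi$.

\begin{lm}\label{avg}
Let $q$ be a quadratic form on $\aA$ such that $q\circ\alpha_t=q$ for all real $t$ and $q\le\kappa\cD$. Then $q\le t_*\cE$.
\end{lm}

\begin{proof}
We have $\|[S_{x,a},\alpha_tX]\|_\sigma=\|\sum_\omega e^{it\omega}[S_{x,a}(\omega),X]\|_\sigma$. The long-time average of $\cD(\alpha_tX)$ is therefore $d^{-2}\sum_{x,a,\omega}\|[S_{x,a}(\omega),X]\|_\sigma^2\le 2\cE(X)/\gamma$. Now average the inequality $q(X)\le\kappa\cD(\alpha_tX)$.
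\end{proof}

For a faithful state $\rho$ on $\aA\otimes\aA_R$, the \emph{entropy production} is
\[
\cI_\cL(\rho)=-\tr\big[(\cL^\dagger\rho)(\log\rho-\log\sigma)\big]\ .
\]
It is the squared norm of the gradient of the entropy in the metric of \cite{CM17}. The next estimate is standard; compare \cite{KT13}.

\begin{lm}\label{ep}
With $X=\rho^{1/2}\sigma^{-1/2}$ we have $\cI_\cL(\rho)\ge4\,\cE(X)$.
\end{lm}

\begin{proof}
Let $r_k$ be the eigenvalues of $\rho$, and let $V_{kl}$ be the entries of $V=S_{x,a}(\omega)$ in an eigenbasis of $\rho$. Since $[\log\sigma,V]=\beta\omega V$,
\[
\cI_\cL(\rho)=\sum_{x,a,\omega}\gamma_{x,a}(\omega)\sum_{k,l}|V_{kl}|^2\,r_l\log\frac{r_l}{e^{-\beta\omega}r_k}\ .
\]
Average this with the expression obtained by the substitution $(\omega,k,l)\mapsto(-\omega,l,k)$. The factor $r_l$ in front of the logarithm becomes $\frac12(r_l-e^{-\beta\omega}r_k)$. Since $(u-v)\log(u/v)\ge4(\sqrt u-\sqrt v)^2$,
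\[
\cI_\cL(\rho)\ge2\sum_{x,a,\omega}\gamma_{x,a}(\omega)\,\big\|V\rho^{1/2}-e^{-\beta\omega/2}\rho^{1/2}V\big\|_2^2\ .
\]
The operator inside the norm equals $[V,X]\sigma^{1/2}$, so the right side is $4\cE(X)$.
\end{proof}

\section{Poincar\'e inequalities on strips}

In this section we show that an observable with small $\cD(X)$ is close to one that is supported on a sparse family of rows. We shall delete interactions along the way, so we need a class of weights that is stable under deletion.

\begin{defi}[Admissible weight]
An \emph{admissible weight} is an operator $\varphi=c\prod_{p\in\eta}v_p$, where $c>0$, $\eta$ is a set of plaquettes, and each $v_p>0$ is a function of $h_p$ with $\|v_p\|\,\|v_p^{-1}\|\le K$. The plaquettes in $\eta$ are called \emph{open}, the others \emph{closed}. For $F\subset\Lambda$, $v_F$ denotes the product of the $v_p$ over the open plaquettes that meet $F$.
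\end{defi}

\subsection{Bounded regions and intervals}

\begin{lm}\label{local}
Let $\varphi$ be admissible and $|F|\le f$. Then
\[
\|X-\tau_FX\|_\varphi^2\le fK^{4f}\sum_{x\in F}\cD_x^\varphi(X)\ .
\]
\end{lm}

\begin{proof}
For $B\in\aA_F$ we have $\varphi^{-1/2}B\varphi^{1/2}=v_F^{-1/2}Bv_F^{1/2}$. At most $4f$ plaquettes meet $F$, so
\begin{equation}\label{right}
\|YB\|_\varphi\le K^{2f}\|B\|\,\|Y\|_\varphi\qquad\text{for all }Y\ .
\end{equation}
Order the sites of $F$ and let $U=\prod_{x\in F}U_x$ with independent Haar unitaries $U_x$. Then $\tau_FX$ is the average of $UXU^*$, and
\[
X-UXU^*=[X,U]U^*=\sum_{x\in F}U_{<x}\,[X,U_x]\,U_{>x}U^*\ .
\]
By \eqref{right}, $\|X-\tau_FX\|_\varphi\le K^{2f}\sum_{x\in F}\cD_x^\varphi(X)^{1/2}$. Apply the Schwarz inequality.
\end{proof}

\begin{lm}\label{product}
Let $\varphi$ be admissible, and let $F_1,\dots,F_k$ be disjoint sets with union $F$, such that no open plaquette meets two of them. Then
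\[
\dist_\varphi(X,\aA_{F^c})^2\le\sum_{j=1}^k\dist_\varphi(X,\aA_{F_j^c})^2\ .
\]
\end{lm}

\begin{proof}
The orthogonal projection onto $\aA_{F_j^c}$ for $\langle\cdot,\cdot\rangle_\varphi$ is
\[
P_jX=\tau_{F_j}(Xv_{F_j})\,\tau_{F_j}(v_{F_j})^{-1}\ .
\]
Indeed, write $\varphi=v_{F_j}v'$ with $v'\in\aA_{F_j^c}$. For $Y\in\aA_{F_j^c}$, both $\langle Y,X\rangle_\varphi$ and $\langle Y,P_jX\rangle_\varphi$ equal $\tr[Y^*\tau_{F_j}(Xv_{F_j})v']$.

For $i\ne j$ the operator $v_{F_j}$ acts trivially on $F_i$, so $P_j$ maps $\aA_{F_i^c}$ into itself. An orthogonal projection that leaves a subspace invariant commutes with the projection onto that subspace. The $P_j$ therefore commute, their product is the projection onto $\aA_{F^c}$, and $I-\prod_jP_j\le\sum_j(I-P_j)$.
\end{proof}

Let $\Gamma_1$ be the union of the rows of $\Lambda$ with index $0$ modulo $6$, and let $\Gamma_2$ be the union of those with index $3$ modulo $6$. For $i=1,2$, the set $\Lambda\setminus\Gamma_i$ is a union of horizontal \emph{strips} of height at most $5$, and no plaquette meets two of these strips. An \emph{interval} is a union of consecutive columns of one strip, and its \emph{length} is the number of these columns. The \emph{bond} between two adjacent columns of a strip is the set of plaquettes that meet both. A bond has at most $6$ elements, and distinct bonds of a strip are disjoint.

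\begin{lm}\label{interval}
For every admissible $\varphi$ and every interval $F$ of length $\ell$,
\[
\dist_\varphi(X,\aA_{F^c})^2\le5K^{20}(2\ell)^m\sum_{x\in F}\cD_x^\varphi(X)\ .
\]
\end{lm}

\begin{proof}
We prove the inequality with the constant $C_k=5K^{20+6k}$ for $\ell\le2^k$, by induction on $k$ and for all admissible weights at once. This suffices, since $K^{6k}\le(2\ell)^m$ for $k=\lceil\log_2\ell\rceil$.

The case $\ell=1$ is Lemma~\ref{local}. If $2\le\ell\le2^k$, split $F$ into two intervals $F_1,F_2$ of length at most $2^{k-1}$. Let $\varphi'$ be obtained from $\varphi$ by closing the plaquettes of the bond between them. We may choose its scalar factor so that $\varphi'\le\varphi\le K^6\varphi'$. By Lemma~\ref{product} and the inductive hypothesis, both applied to $\varphi'$,
\[
\dist_\varphi(X,\aA_{F^c})^2\le K^6\dist_{\varphi'}(X,\aA_{F^c})^2\le K^6C_{k-1}\sum_{x\in F}\cD_x^{\varphi'}(X)\le C_k\sum_{x\in F}\cD_x^{\varphi}(X)\ .\qedhere
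\]
\end{proof}

\subsection{Random deletion of interactions}

The constant in Lemma~\ref{interval} grows polynomially with $\ell$. We remove this growth by writing $\sigma$ as a mixture of weights for which the strips break into short pieces.

Let $w_p=e^{\beta(J-h_p)}$, so that $\one\le w_p\le\frac K2\one$ and $\sigma$ is a multiple of $\prod_pw_p$. For each set $\eta$ of plaquettes define
\begin{equation}\label{mixture}
\pi_\eta=\prod_{p\in\eta}\Big(\one-\frac1{2w_p}\Big)\prod_{p\notin\eta}\frac1{2w_p}\ ,\qquad\sigma_\eta=\pi_\eta\,\sigma\ .
\end{equation}
Then $\pi_\eta>0$, $\sum_\eta\pi_\eta=\one$ and $\sum_\eta\sigma_\eta=\sigma$. Each $\sigma_\eta$ is an admissible weight, with open set $\eta$ and $v_p=w_p-\frac12$. On each joint eigenspace of the $h_p$, the numbers $\pi_\eta$ form a product probability measure, under which each plaquette is closed with probability at least $1/K$.

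\begin{thm}\label{strips}
For $i=1,2$ and all $X\in\aA$,
\[
\sum_\eta\dist_{\sigma_\eta}(X,\aA_{\Gamma_i})^2\le5K^{20}(4mK^6)^m\,\cD(X)\ .
\]
\end{thm}

\begin{proof}
Given $\eta$, call a bond \emph{cut} if all its plaquettes are closed. The cut bonds divide the strips of $\Lambda\setminus\Gamma_i$ into intervals, and no open plaquette meets two of these intervals. For $x\notin\Gamma_i$, let $\ell_x(\eta)$ be the length of the one that contains $x$. Lemmas~\ref{product} and~\ref{interval} give
\begin{equation}\label{fixedeta}
\dist_{\sigma_\eta}(X,\aA_{\Gamma_i})^2\le5K^{20}\sum_{x\notin\Gamma_i}(2\ell_x(\eta))^m\,\cD_x^{\sigma_\eta}(X)\ .
\end{equation}

On a joint eigenspace of the $h_p$, the bonds of a strip are cut independently, each with probability at least $K^{-6}$. Hence $\ell_x$ is stochastically dominated by $G+G'$, where $G$ and $G'$ are geometric variables on $\{1,2,\dots\}$ with parameter $K^{-6}$. Since $\mathbb E\,G^m\le\mathbb E\,[G(G+1)\cdots(G+m-1)]=m!\,K^{6m}$, Minkowski's inequality yields $\mathbb E\,(2\ell_x)^m\le(4mK^6)^m$. This holds on every joint eigenspace, and therefore
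\[
\sum_\eta(2\ell_x(\eta))^m\,\sigma_\eta\le(4mK^6)^m\,\sigma
\]
as operators. Sum \eqref{fixedeta} over $\eta$, and use that $\cD_x^\varphi$ is linear and increasing in $\varphi$.
\end{proof}

\section{The slow modes are classical}

The approximations furnished by Theorem~\ref{strips} are not controlled in operator norm, and the projections that produce them need not be positive maps. We repair both defects at the cost of thickening the rows.

Let $\Gamma_i^+$ consist of $\Gamma_i$ and the rows adjacent to it. The sets $\Gamma_1^+$ and $\Gamma_2^+$ are disjoint. Define
\[
\cN_i=\big\{Y\in\aA_{\Gamma_i^+}\ :\ [Y,h_p]=0\text{ for all }p\big\}\ .
\]
These are unital $*$-algebras that commute with each other, and with $H$, $\pi_\eta$ and $\sigma_\eta$.

Let $T_i$ be the trace-preserving conditional expectation onto $\cN_i$. Then $T_i(\sigma_\eta)$ is positive, invertible and central in $\cN_i$, and
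\[
E_i^\eta X=T_i(\sigma_\eta)^{-1}\,T_i\big(\sigma_\eta^{1/2}X\sigma_\eta^{1/2}\big)
\]
defines a unital completely positive $\cN_i$-bimodule map onto $\cN_i$. For $Y\in\cN_i$,
\[
\langle Y,E_i^\eta X\rangle_{\sigma_\eta}=\tr\big[Y^*\sigma_\eta^{1/2}X\sigma_\eta^{1/2}\big]=\langle Y,X\rangle_{\sigma_\eta}\ ,
\]
so $E_i^\eta$ is the orthogonal projection onto $\cN_i$ for $\langle\cdot,\cdot\rangle_{\sigma_\eta}$.

\begin{lm}\label{clean}
For $i=1,2$, the form $q_i(X)=\sum_\eta\|X-E_i^\eta X\|_{\sigma_\eta}^2$ satisfies $q_i\le\kappa\cD$ and $q_i\le t_*\cE$.
\end{lm}

\begin{proof}
Let $\Pi_pX=\sum_ee Xe$, where $e$ runs over the spectral projections of $h_p$, and let $\Pi=\prod_p\Pi_p$. The $\Pi_p$ are commuting orthogonal projections for each $\langle\cdot,\cdot\rangle_{\sigma_\eta}$, and the range of $\Pi_p$ contains $\aA_{p^c}$. Each site lies in at most four plaquettes, so by Lemma~\ref{local},
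\begin{equation}\label{pinch}
\|X-\Pi X\|_{\sigma_\eta}^2\le\sum_p\|X-\tau_pX\|_{\sigma_\eta}^2\le16K^{16}\sum_x\cD_x^{\sigma_\eta}(X)\ .
\end{equation}

If $Y\in\aA_{\Gamma_i}$, then $\Pi_pY=Y$ unless $p$ meets $\Gamma_i$. As the $\Pi_p$ commute, it follows that $\Pi Y\in\cN_i$. Since $\Pi$ is a contraction,
\[
\|X-E_i^\eta X\|_{\sigma_\eta}\le\|X-\Pi Y\|_{\sigma_\eta}\le\|X-\Pi X\|_{\sigma_\eta}+\|X-Y\|_{\sigma_\eta}\ .
\]
Minimize over $Y$, square, and sum over $\eta$. By \eqref{pinch} and Theorem~\ref{strips},
\[
q_i\le\big(32K^{16}+10K^{20}(4mK^6)^m\big)\cD\le\kappa\cD\ .
\]
Finally, $\alpha_t$ is an isometry for each $\|\cdot\|_{\sigma_\eta}$ and fixes $\cN_i$ pointwise. Thus $q_i\circ\alpha_t=q_i$, and Lemma~\ref{avg} applies.
\end{proof}

We can now define the channel of \eqref{intro1}. It depends on $H$ and $\beta$, but not on the bath.

\begin{thm}\label{main}
Let $H$ be a commuting Hamiltonian of strength $J$ on $\Lambda$, let $\beta>0$, and let
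\begin{equation}\label{theta}
\Theta X=\sum_\eta\pi_\eta\,E_1^\eta E_2^\eta E_1^\eta X\ .
\end{equation}
Then $\Theta$ is entanglement-breaking and satisfies the $\sigma$-DBC. Moreover, for all $X$,
\begin{equation}\label{mainineq}
\langle X,(I-\Theta)X\rangle_\sigma\le5\kappa\,\cD(X)\qquad\text{and}\qquad\langle X,(I-\Theta)X\rangle_\sigma\le5t_*\,\cE(X)\ .
\end{equation}
\end{thm}

\begin{proof}
Let $Y\in\cN_1$ and $N\in\cN_2$. Since $Y$ and $N$ commute,
\[
N\,E_2^\eta(Y)=E_2^\eta(NY)=E_2^\eta(YN)=E_2^\eta(Y)\,N\ .
\]
Hence the unital positive map $E_2^\eta E_1^\eta$ takes its values in the center of $\cN_2$. If $e_z$ are the minimal projections of this center, there are density matrices $\varphi_{\eta,z}$ with $E_2^\eta E_1^\eta X=\sum_z\tr[\varphi_{\eta,z}X]\,e_z$. Therefore
\begin{equation}\label{holevo}
\Theta X=\sum_{\eta,z}\tr[\varphi_{\eta,z}X]\,M_{\eta,z}\ ,\qquad M_{\eta,z}=\pi_\eta E_1^\eta(e_z)\ .
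\end{equation}
The operators $M_{\eta,z}$ are positive because $\pi_\eta$ commutes with $\cN_1$, and they sum to $\one$. Thus $\Theta$ is entanglement-breaking.

For $W\in\cN_1$ we have $\langle Y,\pi_\eta W\rangle_\sigma=\tr[Y^*W\pi_\eta\sigma]=\langle Y,W\rangle_{\sigma_\eta}$. Consequently
\[
\langle Y,\Theta X\rangle_\sigma=\sum_\eta\big\langle E_2^\eta E_1^\eta Y,\,E_2^\eta E_1^\eta X\big\rangle_{\sigma_\eta}\ ,
\]
which shows that $\Theta$ is self-adjoint and positive semidefinite. By Pythagoras' theorem,
\[
\langle X,(I-\Theta)X\rangle_\sigma=\sum_\eta\Big(\|X-E_1^\eta X\|_{\sigma_\eta}^2+\|(I-E_2^\eta)E_1^\eta X\|_{\sigma_\eta}^2\Big)\ .
\]
The last norm is at most $\|X-E_2^\eta X\|_{\sigma_\eta}+\|X-E_1^\eta X\|_{\sigma_\eta}$. The right side is therefore at most $3q_1(X)+2q_2(X)$, and Lemma~\ref{clean} gives \eqref{mainineq}.
\end{proof}

\begin{remark}
By \eqref{holevo}, $\Theta$ has the same nonzero eigenvalues as the stochastic matrix with entries $\tr[\varphi_{\eta,z}M_{\eta',z'}]$. Let $1=\mu_0\ge\mu_1\ge\cdots$ be the eigenvalues of $\Theta$, and let $0=\lambda_0\le\lambda_1\le\cdots$ be those of $-\cL$. The min-max principle gives $\lambda_k\ge(1-\mu_k)/(5t_*)$ for all $k$. Every small eigenvalue of the quantum generator is thus accounted for by a slow mode of one classical Markov chain.
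\end{remark}

\begin{thm}\label{comm}
For all $X,Z\in\aA$, the inequality \eqref{intro2} holds. In particular:

\smallskip
\noindent{\it (1)} If $X$ and $Z$ are anticommuting unitaries, then $\max\{\cE(X),\cE(Z)\}\ge1/(4t_*)$.

\smallskip
\noindent{\it (2)} For all $X,Z$ and $t>0$, $\big\|[e^{t\cL}X,e^{t\cL}Z]\big\|_\sigma\le2\sqrt{t_*/t}\;\|X\|\,\|Z\|$.
\end{thm}

\begin{proof}
Fix $\eta$, and let $X'=E_1^\eta X$ and $Z'=E_2^\eta Z$. These operators commute with each other and with $\sigma_\eta$, and $\|X'\|\le\|X\|$, $\|Z'\|\le\|Z\|$. From $XZ-X'Z'=X(Z-Z')+(X-X')Z'$ we obtain
\[
\|XZ-X'Z'\|_{\sigma_\eta}\le\|X\|\,\|Z-Z'\|_{\sigma_\eta}+\|Z\|\,\|X-X'\|_{\sigma_\eta}\ ,
\]
and the same bound holds for $ZX-Z'X'$. Hence $\|[X,Z]\|_{\sigma_\eta}$ is at most twice the right side. Take the $\ell^2$ norm in $\eta$ and apply Lemma~\ref{clean} to get \eqref{intro2}.

In {\it (1)} we have $\|[X,Z]\|_\sigma=2$. For {\it (2)}, use $\|e^{t\cL}X\|\le\|X\|$ together with the bound $\cE(e^{t\cL}X)\le\|X\|_\sigma^2/(2et)$, which follows from the spectral theorem.
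\end{proof}

\begin{remark}\label{block}
Consider a commuting Hamiltonian of finite range on a rectangle or a torus. Fold the torus once in each direction, and group the spins into blocks of at most $f$ spins. This brings the Hamiltonian into the form \eqref{ham}, with the blocks as sites. (Nothing above requires the sites to have equal dimension.) The bath may then couple to single spins only, rather than to all operators on a block. This changes only the constant. A block $F$ meets at most four plaquettes, so the proof of Lemma~\ref{local} bounds $\|X-\tau_FX\|_\sigma^2$ by $fK^4$ times the sum of the single-spin forms in $F$. Moreover, for a unitary $U\in\aA_F$,
\[
\|[U,X]\|_\sigma=\|[U,X-\tau_FX]\|_\sigma\le(1+K^2)\|X-\tau_FX\|_\sigma\ .
\]
All our results therefore hold for single-spin couplings, with $t_*$ multiplied by $fK^4(1+K^2)^2$.
\end{remark}

\section{Entropy dissipation and the lifetime of a quantum memory}

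We now pass from observables to states. The first step holds for any channel with an invariant state.

\begin{lm}\label{purify}
Let $\Theta$ be a unital completely positive map that satisfies the $\sigma$-DBC. Let $\rho$ be a state on $\aA\otimes\aA_R$, and let $X$ be any operator with $X\sigma X^*=\rho$. Then
\[
\|\rho-\Theta^\dagger\rho\|_1^2\le8\,\langle X,(I-\Theta)X\rangle_\sigma\ .
\]
\end{lm}

\begin{proof}
Write $\Theta Y=\sum_bB_b^*YB_b$, and form the block rows $u=(B_bX\sigma^{1/2})_b$ and $v=(XB_b\sigma^{1/2})_b$. Then $uu^*=\Theta^\dagger\rho$ and $vv^*=X(\Theta^\dagger\sigma)X^*=\rho$. Thus $u$ and $v$ have unit Hilbert--Schmidt norm, and $\tr[u^*v]=\langle X,\Theta X\rangle_\sigma$. It follows that
\[
\|uu^*-vv^*\|_1^2\le4\|u-v\|_2^2=8\big(1-\langle X,\Theta X\rangle_\sigma\big)\ .
\]
Since $\|X\|_\sigma=1$, this is the claim.
\end{proof}

Combining Lemma~\ref{purify}, Theorem~\ref{main} and Lemma~\ref{ep}, we obtain:

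\begin{thm}[Entropy dissipation inequality]\label{diss}
For every reference system $R$ and every faithful state $\rho$ on $\aA\otimes\aA_R$,
\begin{equation}\label{dissineq}
\|\rho-\Theta^\dagger\rho\|_1^2\le10\,t_*\,\cI_\cL(\rho)\ .
\end{equation}
\end{thm}

The state $\Theta^\dagger\rho$ is separable. So \eqref{dissineq} plays the role of the generalized logarithmic Sobolev inequality of \cite{CM17}, with the distance to equilibrium replaced by a distance to the separable states.

In integrating it we may add to $\cL$ any QMS generator $\cL'$ with $\cL'^\dagger\sigma=0$. This covers the Hamiltonian part of the evolution and the Lamb shift. It also covers any further Markovian operation, local or not, that preserves the Gibbs state. Let $\cP_t=e^{t(\cL+\cL')}$, and for $T>0$ define
\[
\Xi_T=\frac1T\int_0^T\cP_{T-t}^\dagger\,\Theta^\dagger\,\cP_t^\dagger\dd t\ .
\]
This channel is entanglement-breaking.

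\begin{thm}\label{life}
Let $\rho$ be any state on $\aA\otimes\aA_R$, let $\rho_R$ be its marginal on $R$, and let $D_t=D(\cP_t^\dagger\rho\,\|\,\sigma\otimes\rho_R)$. Then
\begin{equation}\label{lifeineq}
\|\cP_T^\dagger\rho-\Xi_T\rho\|_1^2\le\frac{10\,t_*}T\,(D_0-D_T)\ .
\end{equation}
In particular, in the diamond norm,
\begin{equation}\label{diamond}
\|\cP_T^\dagger-\Xi_T\|_\diamond^2\le\frac{20\,t_*(\log d+\beta J)\,n}T\ .
\end{equation}
\end{thm}

\begin{proof}
With $S$ the von Neumann entropy, $D(\rho\|\sigma\otimes\rho_R)=S(\rho_R)-S(\rho)-\tr[\rho\log\sigma]$. This is continuous in $\rho$, so we may assume that $\rho$ is faithful. Then $\rho\ge c\,\sigma\otimes\one$ for some $c>0$, and the same holds for $\rho_t=\cP_t^\dagger\rho$. The marginal on $R$ does not change in time, so
\[
-\frac{\mathrm d}{\mathrm dt}D_t=\cI_\cL(\rho_t)+\cI_{\cL'}(\rho_t)\ge\cI_\cL(\rho_t)\ ,
\]
where $\cI_{\cL'}\ge0$ by the monotonicity of the relative entropy \cite{Sp78}. Channels contract the trace norm. Hence, by the Schwarz inequality and \eqref{dissineq},
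\[
\|\cP_T^\dagger\rho-\Xi_T\rho\|_1^2\le\frac1T\int_0^T\|\rho_t-\Theta^\dagger\rho_t\|_1^2\dd t\le\frac{10\,t_*}T\int_0^T\cI_\cL(\rho_t)\dd t\ ,
\]
which gives \eqref{lifeineq}.

For \eqref{diamond}, note that $D_T\ge0$, that $S(\rho_R)-S(\rho)\le n\log d$ by the Araki--Lieb inequality, and that $-\log\sigma\le n\log d+2\beta Jn$.
\end{proof}

A \emph{memory} for a $k$-level system consists of an encoding channel into $\aA$, the evolution $\cP_T^\dagger$, and a decoding channel. The two channels are arbitrary. They may be nonlocal and may depend on $T$. The \emph{entanglement fidelity} $F_T$ is the overlap of the output with the input, when the input is maximally entangled with a $k$-level reference system. A separable state has overlap at most $1/k$ with a maximally entangled one. Theorem~\ref{life}, applied to the encoded state $\rho$, therefore yields:

\begin{cor}\label{memory}
Every memory satisfies
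\[
F_T\le\frac1k+\sqrt{\frac{5t_*(D_0-D_T)}{2T}}\le\frac1k+\sqrt{\frac{5t_*(\log d+\beta J)\,n}T}\ .
\]
\end{cor}

Thus a fidelity $F_T\ge\frac1k+\delta$ requires the dissipation of at least $2\delta^2T/(5t_*)$ units of relative entropy. Only the entropy actually dissipated enters. Placing the qubit in a long-lived metastable phase is of no help, however small the Gibbs weight of that phase may be.

\section{Examples}

\subsection{Topological codes}

By Remark~\ref{block}, our results apply to all planar stabilizer Hamiltonians, to Kitaev's quantum doubles and their twisted versions, and to the string-net models of Levin and Wen \cite{LW05}. They continue to apply if one adds boundaries or defect lines, lets the couplings vary from site to site, or lets them be controlled by a classical spin system in any of its phases. Defect lines, for instance, were proposed in \cite{BAP14} as a way to prolong the lifetime.

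Suppose that the Hilbert space factors as $\C^k\otimes\mathcal H'$ with $H=\one\otimes H'$, as it does for stabilizer codes. Encode into the first factor and leave the second in its Gibbs state. Then $D_0=2\log k$, and for every decoder and every system size,
\[
F_T\le\frac1k+\sqrt{5t_*\log k/T}\ .
\]
More generally, if the encoded state satisfies $\rho\le M\,\sigma\otimes\rho_R$, then $D_0\le\log M$, and the lifetime is at most of order $t_*\log M$.

\subsection{The Ising ferromagnet}

Let $H$ be the Ising Hamiltonian on an $L\times L$ square, with the Pauli matrices as couplings to the bath. The restriction of $\cL$ to the diagonal matrices is a Glauber dynamics. At low temperature its gap is exponentially small in $L$ \cite{Th89}. Hence $\Theta$ cannot be replaced by $X\mapsto\tr[\sigma X]\one$ in \eqref{mainineq}. The sign of the magnetization stores a classical bit, and a stored bit achieves entanglement fidelity $1/2$. The term $1/k$ in Corollary~\ref{memory} therefore cannot be lowered for $k=2$.

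\subsection{The four-dimensional toric code}

For this commuting Hamiltonian at low temperature there are anticommuting involutions whose Dirichlet forms are exponentially small in the linear size \cite{AHHH10}. Theorem~\ref{comm} is thus false in four dimensions. The dimension enters our proof at a single point: a strip can be cut by closing a bounded number of plaquettes.

\appendix

\section{Generators without detailed balance}

Several recent models of thermalization satisfy only the weaker KMS form of detailed balance. We show here that no symmetry of the generator is needed for Theorems~\ref{diss} and~\ref{life}, as long as the Gibbs state is invariant and the noise reaches every site. Related comparisons between the entropy production and the Dirichlet form appear in \cite{GW26,Wa26}.

\begin{thm}\label{general}
Let $\cL X=i[H_0,X]+\sum_j\big(V_j^*XV_j-\frac12\{V_j^*V_j,X\}\big)$ be any QMS generator on $\aA$ such that $\cL^\dagger\sigma=0$ and, for some $\gamma>0$,
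\begin{equation}\label{dom}
\sum_j\|[V_j,X]\|_\sigma^2\ge\gamma\,\cD(X)\qquad\text{for all }X\ .
\end{equation}
Then Theorem~\ref{diss}, Theorem~\ref{life} and Corollary~\ref{memory} hold for $\cL$, with $t_*=4\kappa/\gamma$.
\end{thm}

\begin{proof}
It suffices to prove \eqref{dissineq}. We start from Kosaki's variational formula \cite{Ko86}. Let $\Delta Y=\sigma Y\rho^{-1}$, and for $s>0$ let
\[
g_s(\rho)=\min_Y\Big\{\tr\big[\rho(\one-Y)^*(\one-Y)\big]+s^{-1}\tr\big[\sigma YY^*\big]\Big\}\ .
\]
The minimizer is $Y_s=s(\Delta+s)^{-1}\one$, and $g_s(\rho)=\tr[\rho^{1/2}\Delta(\Delta+s)^{-1}\rho^{1/2}]$. By the spectral theorem for $\Delta$,
\[
\tr[\rho(\log\rho-\log\sigma)]=\int_0^\infty\Big(\frac1{1+s}-g_s(\rho)\Big)\frac{\mathrm ds}s\ .
\]

Differentiate $g_s$ in the direction $\cL^\dagger\rho$. Since $Y_s$ is a minimizer and $\cL^\dagger\sigma=0$, the derivative equals
\[
\tr\big[\rho\,\cL\big((\one-Y_s)^*(\one-Y_s)\big)\big]+s^{-1}\tr\big[\sigma\,\cL(Y_sY_s^*)\big]\ .
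\]
Expand both terms by means of the identity
\[
\cL(Y^*Y)=\cL(Y)^*Y+Y^*\cL(Y)+\sum_j[V_j,Y]^*[V_j,Y]\ .
\]
The terms that contain $\cL Y_s$ add up to the first variation of the minimized functional in the direction $\cL Y_s$, which is zero. What remains is $\sum_j\big(\|[V_j,Y_s]\|_\rho^2+s^{-1}\|[V_j,Y_s^*]\|_\sigma^2\big)$. Dropping the first of these two terms and using \eqref{dom},
\[
\cI_\cL(\rho)\ge\gamma\int_0^\infty\cD(Y_s^*)\,\frac{\mathrm ds}{s^2}\ .
\]

For $r>0$ we have $(1+r)^{-1}=\int_\R r^{-1/2+it}(2\cosh\pi t)^{-1}\dd t$. Therefore
\[
Y_s^*=\int_\R\frac{s^{1/2+it}}{2\cosh\pi t}\,X_t\dd t\ ,\qquad X_t=\rho^{1/2+it}\sigma^{-1/2-it}\ ,
\]
and Plancherel's theorem in the variable $\log s$ gives
\[
\cI_\cL(\rho)\ge\gamma\int_\R\cD(X_t)\,\frac{\pi}{2\cosh^2\pi t}\dd t\ .
\]
The weight in this integral is a probability density, and $X_t\sigma X_t^*=\rho$ for every $t$. By Lemma~\ref{purify} and the first inequality in \eqref{mainineq}, $\|\rho-\Theta^\dagger\rho\|_1^2\le40\kappa\,\cD(X_t)$. Averaging over $t$ proves \eqref{dissineq} with $t_*=4\kappa/\gamma$.
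\end{proof}

\begin{thebibliography}{99}

\bibitem{Al76} R.~Alicki, On the detailed balance condition for non-Hamiltonian systems, Rep. Math. Phys. 10 (1976), 249--258.

\bibitem{AFH09} R.~Alicki, M.~Fannes and M.~Horodecki, On thermalization in Kitaev's 2D model, J. Phys. A 42 (2009), 065303.

\bibitem{AHHH10} R.~Alicki, M.~Horodecki, P.~Horodecki and R.~Horodecki, On thermal stability of topological qubit in Kitaev's 4D model, Open Syst. Inf. Dyn. 17 (2010), 1--20.

\bibitem{BCV25} T.~Bergamaschi, C.-F.~Chen and U.~Vazirani, A structural theory of quantum metastability: Markov properties and area laws, arXiv:2510.08538.

\bibitem{BPT10} S.~Bravyi, D.~Poulin and B.~Terhal, Tradeoffs for reliable quantum information storage in 2D systems, Phys. Rev. Lett. 104 (2010), 050503.

\bibitem{BT09} S.~Bravyi and B.~Terhal, A no-go theorem for a two-dimensional self-correcting quantum memory based on stabilizer codes, New J. Phys. 11 (2009), 043029.

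\bibitem{BV05} S.~Bravyi and M.~Vyalyi, Commutative version of the local Hamiltonian problem and common eigenspace problem, Quantum Inf. Comput. 5 (2005), 187--215.

\bibitem{BAP14} B.~J.~Brown, A.~Al-Shimary and J.~K.~Pachos, Entropic barriers for two-dimensional quantum memories, Phys. Rev. Lett. 112 (2014), 120503.

\bibitem{BLPSW16} B.~J.~Brown, D.~Loss, J.~K.~Pachos, C.~N.~Self and J.~R.~Wootton, Quantum memories at finite temperature, Rev. Mod. Phys. 88 (2016), 045005.

\bibitem{CM17} E.~A.~Carlen and J.~Maas, Gradient flow and entropy inequalities for quantum Markov semigroups with detailed balance, J. Funct. Anal. 273 (2017), 1810--1869.

\bibitem{CDL26} H.~Chen, Z.~Ding and J.~Lu, Size-independent logarithmic Sobolev inequalities for quantum Gibbs samplers, arXiv:2610.31571.

\bibitem{Da74} E.~B.~Davies, Markovian master equations, Comm. Math. Phys. 39 (1974), 91--110.

\bibitem{DKLP02} E.~Dennis, A.~Kitaev, A.~Landahl and J.~Preskill, Topological quantum memory, J. Math. Phys. 43 (2002), 4452--4505.

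\bibitem{ES88} R.~G.~Edwards and A.~D.~Sokal, Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm, Phys. Rev. D 38 (1988), 2009--2012.

\bibitem{GGW26} L.~Gao, J.~Guo and S.~Wang, Complete modified logarithmic Sobolev inequalities for one-dimensional quantum spin chain, arXiv:2610.28600.

\bibitem{GW26} L.~Gao and L.~Wang, Complete entropy contraction from conditional hyperboundedness, arXiv:2610.35863.

\bibitem{HP12} J.~Haah and J.~Preskill, Logical-operator tradeoff for local quantum codes, Phys. Rev. A 86 (2012), 032308.

\bibitem{Ha11} M.~B.~Hastings, Topological order at nonzero temperature, Phys. Rev. Lett. 107 (2011), 210501.

\bibitem{HS87} R.~Holley and D.~Stroock, Logarithmic Sobolev inequalities and stochastic Ising models, J. Stat. Phys. 46 (1987), 1159--1194.

\bibitem{HSR03} M.~Horodecki, P.~W.~Shor and M.~B.~Ruskai, Entanglement breaking channels, Rev. Math. Phys. 15 (2003), 629--641.

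\bibitem{KT13} M.~J.~Kastoryano and K.~Temme, Quantum logarithmic Sobolev inequalities and rapid mixing, J. Math. Phys. 54 (2013), 052202.

\bibitem{KLT16} A.~K\'om\'ar, O.~Landon-Cardinal and K.~Temme, Necessity of an energy barrier for self-correction of Abelian quantum doubles, Phys. Rev. A 93 (2016), 052337.

\bibitem{Ko86} H.~Kosaki, Relative entropy of states: a variational expression, J. Operator Theory 16 (1986), 335--348.

\bibitem{LP13} O.~Landon-Cardinal and D.~Poulin, Local topological order inhibits thermal stability in 2D, Phys. Rev. Lett. 110 (2013), 090502.

\bibitem{LW05} M.~A.~Levin and X.-G.~Wen, String-net condensation: a physical mechanism for topological phases, Phys. Rev. B 71 (2005), 045110.

\bibitem{LPP23} A.~Lucia, D.~P\'erez-Garc\'ia and A.~P\'erez-Hern\'andez, Thermalization in Kitaev's quantum double models via tensor network techniques, Forum Math. Sigma 11 (2023), e107.

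\bibitem{Sp78} H.~Spohn, Entropy production for quantum dynamical semigroups, J. Math. Phys. 19 (1978), 1227--1230.

\bibitem{S26} S.~Stengele, \'A.~Capel, L.~Gao, A.~Lucia, D.~P\'erez-Garc\'ia, A.~P\'erez-Hern\'andez, C.~Rouz\'e and S.~Warzel, Modified logarithmic Sobolev inequalities for Abelian quantum double models, arXiv:2605.19640.

\bibitem{Te17} K.~Temme, Thermalization time bounds for Pauli stabilizer Hamiltonians, Comm. Math. Phys. 350 (2017), 603--637.

\bibitem{Th89} L.~E.~Thomas, Bound on the mass gap for finite volume stochastic Ising models at low temperature, Comm. Math. Phys. 126 (1989), 1--11.

\bibitem{Wa26} L.~Wang, Sharp $L_p$-regularity for quantum Markov semigroups, arXiv:2611.21411.

\end{thebibliography}

\end{document}
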